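\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newenvironment{proof}{\medskip\noindent{\bf Proof:}\hspace{1mm}}{\hfill$\Box$\medskip}

\title{Chessboard estimates and hypergraph norms\\ come from reflection groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The chessboard estimate of statistical mechanics and the H\"older-type inequalities behind the Schatten and Gowers norms are proved by applying the Cauchy--Schwarz inequality across mirrors. We show that such inequalities never hold for any other reason. A coloured graph satisfies the chessboard estimate on a colour class, for all non-negative interactions, if and only if a finite reflection group acts on the graph through mirrors and is transitive on that class. We use this to determine, for every $r$, which $r$-partite $r$-uniform hypergraphs are weakly norming and which are norming. This answers a question of Lov\'asz in every uniformity.
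\end{abstract}

\section{Introduction}

Many inequalities in extremal graph theory bound the density of one graph in terms of the densities of simpler ones. The best known was conjectured by Erd\H{o}s and Simonovits and by Sidorenko \cite{Si}: in a graph of edge density $p$, a bipartite graph with $m$ edges should have homomorphism density at least $p^m$. Conlon, Fox and Sudakov \cite{CFS} proved this when one vertex is joined to the whole opposite part, and obtained a bound with a larger exponent in general. Many further cases followed, but a counterexample has now been announced \cite{OAI}. One would therefore like exact descriptions of the graphs that satisfy inequalities of this kind. We give such a description for a strong form of the inequality, discussed at the end of \cite{CFS}, which says that the density defines a norm.

The natural setting for this question is that of hypergraphs. By an {\it $r$-graph} $H$ we mean a non-empty set of edges $e=(e_1,\ldots,e_r)\in V_1\times\cdots\times V_r$, where the {\it parts} $V_i$ are finite and disjoint and every vertex lies in an edge. Let $m$ be the number of edges. For bounded measurable functions $h_e:[0,1]^r\to\mathbb{R}$, put
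$$t_H((h_e))=\int\prod_e h_e(x_{e_1},\ldots,x_{e_r})\prod_v dx_v.$$
We write $t_H(h)$ when every $h_e$ equals $h$, and set $\|h\|_H=|t_H(h)|^{1/m}$. The $r$-graph $H$ is {\it norming} if $\|\cdot\|_H$ is a seminorm, and {\it weakly norming} if $h\mapsto\|\,|h|\,\|_H$ is a norm. Hatami \cite{Ha1,Ha2} observed that these properties are equivalent to the H\"older-type inequality
\begin{equation}\label{holder}
|t_H((h_e))|\le\prod_e\|h_e\|_H
\end{equation}
for real and for non-negative functions, respectively. Taking all but one of the functions to be constant gives Sidorenko's inequality $t_H(h)\ge(\int h)^m$ for $h\ge0$. The even Schatten norms and the octahedral norms of Gowers \cite{Go} are of the form $\|\cdot\|_H$. Lov\'asz (see \cite{Lo}) asked which graphs give norms, and Hatami \cite{Ha2} initiated the study of the question for hypergraphs.

The known examples come from a construction of Conlon and Lee \cite{CL}. Let $\Gamma$ be a finite reflection group and let $S_1,\ldots,S_r$ be sets of simple reflections. The associated {\it reflection $r$-graph} has parts $V_i=\Gamma/\langle S_i\rangle$ and edges $(g\langle S_1\rangle,\ldots,g\langle S_r\rangle)$ for $g\in\Gamma$. Conlon and Lee showed that these are weakly norming, and suggested that there are no other weakly norming graphs. The published necessary conditions are much weaker. Sidorenko \cite{Si2} proved that weakly norming graphs are edge-transitive, while Kr\'al', Martins, Pach and Wrochna \cite{KMPW} showed that this is not sufficient. Further restrictions appear in \cite{GHL,LSc,LSi}.

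Inequality (\ref{holder}) is a special case of the chessboard estimate, which was introduced for lattice spin systems in \cite{FL,FILS}. A {\it coloured graph} $G$ is a finite graph with a proper vertex colouring $c$. Its automorphisms are required to preserve colours. Fix a colour class $U$. Let $\Omega$ be a finite set, let $W:\Omega^2\to[0,\infty)$ be symmetric, and let $w_c:\Omega\to[0,\infty)$ be given for each colour other than that of $U$. For functions $f_u$ on $\Omega$, put
$$Z((f_u))=\sum_{\phi:V(G)\to\Omega}\ \prod_{u\in U}f_u(\phi(u))\prod_{v\notin U}w_{c(v)}(\phi(v))\prod_{vv'\in E(G)}W(\phi(v),\phi(v')),$$
and write $Z(f)$ when every $f_u$ equals $f$. We say that $G$ satisfies the {\it chessboard estimate on $U$} if, for all such data and all $f_u\ge0$,
\begin{equation}\label{chess}
Z((f_u))\le\prod_{u\in U}Z(f_u)^{1/|U|}.
\end{equation}

The standard proof of (\ref{chess}) needs mirrors. Let $\Gamma$ be a finite group generated by orthogonal reflections of a Euclidean space, the trivial group being allowed. A {\it mirror action} of $\Gamma$ on $G$ is an action by automorphisms, together with an equivariant map $\pi$ from $V(G)$ to that space, such that for every reflection $s\in\Gamma$:
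\begin{itemize}
\item $s$ fixes each vertex $v$ for which $\pi(v)$ lies on the mirror of $s$;
\item no edge joins vertices whose images lie strictly on opposite sides of that mirror.
\end{itemize}
Our main result is that the mirrors must exist whenever the estimate holds.

\begin{theorem}\label{main1}
A coloured graph satisfies the chessboard estimate on a colour class $U$ if and only if it admits a mirror action of a finite reflection group which is transitive on $U$.
\end{theorem}

Applying this to incidence graphs gives the converse of the theorem of Conlon and Lee.

\begin{theorem}\label{main2}
For every $r$, an $r$-graph is weakly norming if and only if it is a reflection $r$-graph.
\end{theorem}

A different choice of $U$ characterizes the one-sided form of (\ref{holder}). Sufficient conditions of this kind were studied by Coregliano \cite{Co}.

\begin{corollary}\label{cor}
Let $H$ be a bipartite graph without isolated vertices, coloured by its parts $A$ and $B$. The inequality
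$$\int\prod_{ab\in E(H)}h_a(x_a,x_b)\le\prod_{a\in A}t_H(h_a)^{1/|A|}$$
holds for all bounded measurable $h_a\ge0$ if and only if $H$ admits a mirror action which is transitive on $A$. Every such $H$ satisfies Sidorenko's inequality.
\end{corollary}

We also settle the signed problem. The components of a reflection $r$-graph are isomorphic, so it is enough to consider connected $r$-graphs.

\begin{theorem}\label{main3}
A connected $r$-graph is norming if and only if it is a reflection $r$-graph for a group whose irreducible factors all act non-trivially and can be ordered as $\Gamma_1,\ldots,\Gamma_k$ so that the following holds. Whenever a reflection $s\in\Gamma_j$ fixes an edge $e$, there is $j'<j$ such that $s$ fixes every edge meeting $e$ in a part on which $\Gamma_{j'}$ acts non-trivially.
\end{theorem}

The condition is vacuous when no reflection fixes an edge, which is the sufficient condition found in \cite{CL}. For connected graphs, restricting to symmetric functions as in \cite{CFS} changes neither property \cite{LSi}.

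A {\it cut involution} is an involutory automorphism which interchanges two vertex sets with no edge meeting both, and fixes all other vertices. Conlon and Lee conjectured that a bipartite graph is weakly norming precisely when its cut involutions generate an edge-transitive group. For $r\ge3$ this criterion is wrong. The graph $C_6\Box C_6$ is edge-transitive but not weakly norming \cite{KMPW}. Take two disjoint copies of it and add one new vertex to every edge. Each part-preserving isomorphism between the copies gives a cut involution of the resulting connected $3$-graph, and these generate an edge-transitive group. Yet functions that ignore the third variable show that the $3$-graph is not weakly norming. Our proof therefore has to find the right cut involutions and discard the twisted ones.

The ``if'' direction of Theorem \ref{main1} is the argument of \cite{FL,FILS,CL}. For the converse, we start from a second variation, a test used for particular graphs in \cite{KMPW,LSc}. The expectation that positivity should force an involution goes back to the positive graph conjecture \cite{ACHLL}. We also use the folding maps familiar from the theory of Coxeter groups \cite{Da}. Section 2 proves Theorem \ref{main1} and its consequences, and Section 3 treats signed functions.

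\section{Proof of Theorem \ref{main1}}

We use some standard facts about a finite reflection group $\Gamma$ (see Sections 1.12 and 1.14 of \cite{Hu}). The mirrors cut the space into chambers, which $\Gamma$ permutes transitively. A closed chamber contains exactly one point of each orbit. The stabilizer of a point is generated by the reflections that fix it. For a point of the closed fundamental chamber $C$, it is generated by a set of simple reflections, and every such set occurs. Finally, a conjugation-invariant set of reflections that generates $\Gamma$ contains every reflection of $\Gamma$.

In particular, in a mirror action $v$ and $\pi(v)$ have the same stabilizer. We say that $v$ lies {\it over} $\pi(v)$. The {\it sides} of a reflection are the sets of vertices lying over its two open half-spaces. Two points that no mirror strictly separates lie in a common closed chamber, namely any one containing their midpoint.

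The {\it fold} along a mirror reflects the open half-space not meeting $C$ and fixes everything else. Some composition of folds takes every closed chamber onto $C$. Indeed, fix $\omega$ in the interior of $C$. A fold that moves a chamber brings its point of $\Gamma\omega$ closer to $\omega$, so it suffices to run through all the mirrors often enough.

A {\it flip} of a coloured graph is a cut involution whose two interchanged sets $L$ and $R$, called its {\it sides}, are non-empty and connected.

Here is an outline of the proof. Split $U$ into two parts. The second variation of (\ref{chess}) shows that a certain matrix, a sum over pairs $a,b$ from different parts, is positive semidefinite. We explore the graph outwards from $a$ and $b$ at the same time, always keeping only those terms in which the two explorations match and share as many vertices as possible. Positivity survives each step, and it guarantees that some term survives too. The process ends with a flip that crosses the partition (Lemma \ref{clean}). Separately, we show that every connected coloured graph has a mirror action which accounts for all its flips, up to a twist on one side (Lemma \ref{structure}). The flips found by the exploration cannot cross the partition merely because of a twist, and transitivity follows.

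A kernel on an infinite set is called positive semidefinite if all its finite principal submatrices are.

\begin{lemma}\label{coeff}
Let $\Xi$ be finite, and suppose that the polynomial
$$M((\xi,t),(\xi',t'))=\sum_{\alpha,\beta}M_{\alpha\beta}(\xi,\xi')\,t^\alpha t'^\beta$$
is a positive semidefinite kernel on $\Xi\times[0,\infty)^q$. Then every $M_{\alpha\alpha}$ is positive semidefinite, and if $M\ne0$ then some $M_{\alpha\alpha}\neq0$.
\end{lemma}
\begin{proof}
Monomials are linearly independent on $[0,\infty)^q$. So each coefficient of a polynomial of bounded degree is a fixed linear combination of its values at finitely many points there. Hence the block matrix $(M_{\alpha\beta})$ is positive semidefinite, and both claims follow.
\end{proof}

A {\it host} consists of a finite set $\Omega$, a symmetric function $W\ge0$ on $\Omega^2$, a function $\mu\ge0$ on $\Omega$, and a function $w_c\ge0$ on $\Omega$ for every colour $c$. We write $w_U$ for the function belonging to the colour of $U$. A point with $\mu=0$ is a {\it ghost}.

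A {\it state} is a triple $\sigma=(a_1,\ldots,a_n;b_1,\ldots,b_n;z_1,\ldots,z_\ell)$ of sequences of vertices of $G$, with all entries distinct. These are the {\it left}, {\it right} and {\it central} vertices, and together they are the {\it labelled} vertices. For $x,y\in\Omega^n$ and $p\in\Omega^\ell$, put
$$K_\sigma(x,y;p)=\sum_\phi\ \prod_{v\ \mathrm{unlabelled}}\mu(\phi(v))w_{c(v)}(\phi(v))\prod_{vv'}W(\phi(v),\phi(v')).$$
The sum is over maps $\phi:V(G)\to\Omega$ taking the three sequences to $x$, $y$ and $p$. The last product is over the edges with at least one unlabelled end. Adding ghosts to a host does not change these sums, but it provides new positions for labelled vertices. A set $\mathcal S$ of states with the same $n$ and $\ell$ is {\it positive} if the matrix $\sum_{\sigma\in\mathcal S}K_\sigma(\cdot,\cdot\,;p)$ is positive semidefinite for every host and every $p$.

\begin{lemma}\label{variation}
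Let $G$ be connected and satisfy the chessboard estimate on $U$, and let $U=P\cup Q$ be a partition into non-empty sets. Then the set $\mathcal S_0$ of states $(a;b;\emptyset)$, with $a,b\in U$ in different parts, is positive.
\end{lemma}
\begin{proof}
By continuity we may assume that all weights of the host are positive. Let $f=\mu w_U$, use the weights $\mu w_c$ for the other colours, and fix $g:\Omega\to\mathbb R$. Take two disjoint copies of the host, with $W=0$ between them. Let $f_\epsilon$ equal $f+\epsilon g$ on the first copy and $f-\epsilon g$ on the second. For $X\subseteq U$, let $Z_X(\epsilon)$ be the value of $Z$ with $f_\epsilon$ at the vertices of $X$ and $f_0$ at the rest of $U$.

As $G$ is connected, only maps into a single copy contribute. The odd powers of $\epsilon$ therefore cancel, and
$$Z_X(\epsilon)=Z_0+\epsilon^2q(X)+O(\epsilon^4),\qquad q(X)=\sum_{a,b\in X,\ a\ne b}\ \sum_{x,y}g(x)g(y)K_{(a;b;\emptyset)}(x,y),$$
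where $Z_0>0$. By (\ref{chess}), $Z_X(\epsilon)\le Z_U(\epsilon)^{|X|/|U|}Z_0^{1-|X|/|U|}$ for small $\epsilon$. Hence $q(X)\le|X|q(U)/|U|$. Adding the cases $X=P$ and $X=Q$ gives $q(U)-q(P)-q(Q)\ge0$, as required.
\end{proof}

The {\it left pattern} of a state records the colour of each $a_i$ and which of the pairs $a_ia_{i'}$ and $a_iz_{i'}$ are edges. The {\it right pattern} is defined in the same way using the $b_i$. A non-empty positive set of states is {\it $j$-good} if
\begin{itemize}
\item[(i)] no state has an edge between a left and a right vertex;
\item[(ii)] all left and right patterns of its states are the same;
\item[(iii)] in every state, $a_1,\ldots,a_j,b_1,\ldots,b_j$ have no unlabelled neighbours.
\end{itemize}
For $j<n$, let $A_\sigma$ and $B_\sigma$ be the sets of unlabelled neighbours of $a_{j+1}$ and $b_{j+1}$. If they have the same size, an {\it extension} of $\sigma$ is obtained by appending $A_\sigma\setminus B_\sigma$, $B_\sigma\setminus A_\sigma$ and $A_\sigma\cap B_\sigma$, each in any order, to the left, right and central sequences.

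\begin{lemma}\label{step}
Let $\mathcal S$ be $j$-good with $j<n$. There are integers $d,k$ and a pattern $\Pi$ with the following properties.
\begin{itemize}
\item[(a)] If $\sigma\in\mathcal S$ and $|A_\sigma|=|B_\sigma|=d$, then $|A_\sigma\cap B_\sigma|\le k$.
\item[(b)] Let $\mathcal T$ be the set of all extensions of states $\sigma\in\mathcal S$ with $|A_\sigma|=|B_\sigma|=d$ and $|A_\sigma\cap B_\sigma|=k$. The states of $\mathcal T$ whose two patterns both equal $\Pi$ form a $(j+1)$-good set.
\end{itemize}
\end{lemma}
\begin{proof}
Write $a^*=a_{j+1}$ and $b^*=b_{j+1}$. For any non-negative function $f$ on $\Omega$, we may add a ghost whose $W$-values are given by $f$, and place $a^*$ or $b^*$ there. So replacing the factors of $K_\sigma$ at $a^*$ and $b^*$ by
$$\prod_{v\in A_\sigma}f(\phi(v))\prod_{v\in B_\sigma}g(\phi(v))$$
and summing over $\sigma\in\mathcal S$ gives a positive semidefinite kernel $M((x,f),(y,g))$. For the one-point host with all weights $1$, this kernel is $\sum_\sigma f^{|A_\sigma|}g^{|B_\sigma|}$. By Lemma \ref{coeff}, there is $d$ such that some state has $|A_\sigma|=|B_\sigma|=d$. Let $k$ be the largest value of $|A_\sigma\cap B_\sigma|$ among these states, so that (a) holds.

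For $\tau\in\mathcal T$, call the appended vertices {\it new}. Define $\widetilde K_\tau$ as $K_\tau$ with two kinds of additional factor. One is the colour weight of each new vertex. The other is the $W$-value of each edge between labelled vertices that has a new end and is not incident with $a^*$ or $b^*$. We claim that $\sum_{\tau\in\mathcal T}\widetilde K_\tau(\cdot,\cdot\,;p)$ is positive semidefinite.

By continuity, assume $\mu>0$. For $i\le k$, add a point $q_i$ with the same values of $W$ and of the $w_c$ as $p_{\ell+i}$, and with $\mu(q_i)=\eta$. To $x\in\Omega^{n+d-k}$ associate the functions
$$f_i=\eta^{-1/2}1_{q_i}\quad(1\le i\le k),\qquad f_{k+i}=1_{x_{n+i}}/\mu(x_{n+i})\quad(1\le i\le d-k),$$
and associate $g_1,\ldots,g_d$ to $y$ in the same way. Substitute $f=\sum t_if_i$ and $g=\sum t'_ig_i$ into $M$. By Lemma \ref{coeff}, the coefficient of $t_1\cdots t_dt'_1\cdots t'_d$ is positive semidefinite in $(x,y)$.

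Only states with $|A_\sigma|=|B_\sigma|=d$ contribute to this coefficient. Each term assigns the $f_i$ bijectively to $A_\sigma$ and the $g_i$ bijectively to $B_\sigma$. These functions supply a factor $\eta^{-k}$, while each vertex mapped to some $q_i$ supplies a factor $\eta$. So the term tends to zero with $\eta$ unless $f_i$ and $g_i$ are assigned to the same vertex for every $i\le k$, and no other vertex is mapped to a $q_i$. By (a), these $k$ vertices then make up all of $A_\sigma\cap B_\sigma$. The limit as $\eta\to0$ is thus $\sum_\tau\widetilde K_\tau$, which proves the claim.

Next we show that every state of $\mathcal T$ satisfies (i). Take a host with one point $o$ of $\mu$-weight $1$ and two ghosts $o',o''$. Let all the other weights be $1$, except that $W(o',o'')=2$. Put the central vertices at $o$, and consider the two constant tuples with entries $o'$ and $o''$. Every edge between a left and a right vertex of $\tau$ appears in $\widetilde K_\tau$. If there are $e(\tau)$ such edges, we obtain a positive semidefinite $2\times2$ matrix with diagonal entries $|\mathcal T|$ and off-diagonal entries $\sum_\tau2^{e(\tau)}$. Hence $e(\tau)=0$ for every $\tau$.

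Finally, take any host and any $p$. Place the central vertices at ghost copies of the entries of $p$, with colour weights $1$ and with $W=1$ among them. For a tuple $x$ and a vector $t$ of non-negative parameters, add ghost copies of the entries of $x$. All these copies have the same $W$-values to $\Omega$ as the originals. The parameters $t$ prescribe the colour weights of the copies of $x$, and their $W$-values to one another and to the copies of $p$. Since there are no edges between left and right vertices, the claim shows that
$$\sum_{\tau\in\mathcal T}t^{\alpha(\tau)}t'^{\beta(\tau)}K_\tau(x,y;p)$$
is a positive semidefinite kernel. By (ii) for $\mathcal S$, the exponents $\alpha(\tau)$ and $\beta(\tau)$ encode the left and right patterns of $\tau$ by the same one-to-one rule. Lemma \ref{coeff} for the one-point host gives a state whose two patterns agree, and we call this pattern $\Pi$. The same lemma for an arbitrary host shows that the states with both patterns equal to $\Pi$ form a positive set. Property (iii) holds for $j+1$ by construction.
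\end{proof}

\begin{lemma}\label{clean}
Under the assumptions of Lemma \ref{variation}, there is a non-empty positive set of states, each with the following properties. Interchanging $a_i$ and $b_i$ for all $i$ defines a flip with sides $L=\{a_i\}$ and $R=\{b_i\}$. The central vertices are the vertices outside $L$ with a neighbour in $L$. The vertices $a_1,b_1\in U$ lie in different parts. Every automorphism that fixes all vertices outside $L$ maps $a_1$ into its own part.
\end{lemma}
\begin{proof}
The set $\mathcal S_0$ is $0$-good, since $U$ is independent. Apply Lemma \ref{step} repeatedly to obtain $j$-good sets $\mathcal S_j$, stopping when $j=n$. This must happen, as $n\le|V(G)|$. Let $\sigma$ be a state in the final set $\mathcal S_n$. Every left vertex other than $a_1$ is adjacent to an earlier one, and every central vertex is adjacent to a left vertex. With (i)--(iii), this gives all the assertions but the last.

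Suppose that $\gamma$ is an automorphism fixing all vertices outside $L$, and that $\gamma a_1$ and $a_1$ lie in different parts. Let $\sigma_j=(a;b;z)\in\mathcal S_j$ be the state from which $\sigma$ descends, and put $\sigma_j^\gamma=(a;\gamma a;z)$. We show by induction that $\sigma_j^\gamma\in\mathcal S_j$. For $j=0$ this is our assumption.

Suppose it holds for some $j<n$. By (i), the unlabelled neighbours of $a_{j+1}$ and $\gamma a_{j+1}$ in $\sigma_j^\gamma$ form the sets $A=A_{\sigma_j}$ and $\gamma A$, both of size $d$. They share the $k$ vertices of $A_{\sigma_j}\cap B_{\sigma_j}$, because these lie outside $L$. By Lemma \ref{step}(a) they share no others. Hence $\sigma_{j+1}^\gamma$ is an extension of $\sigma_j^\gamma$. Both its patterns are $\Pi$, so it belongs to $\mathcal S_{j+1}$.

For $j=n$ we conclude that $L$ and $\gamma L$ are disjoint. This is impossible, since $\gamma L=L$.
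\end{proof}

We now build a reflection group out of flips. For a flip $t$ with sides $L$ and $R$, let $\theta_t$ be the largest adjacency eigenvalue of $G[L]$. Let $\psi_t\in\mathbb R^{V(G)}$ be the unit vector which is a positive Perron eigenvector on $L$ and satisfies $t\psi_t=-\psi_t$. It is negative on $R$, vanishes outside $L\cup R$, and is an eigenvector of $G$ with eigenvalue $\theta_t$.

\begin{lemma}\label{perron}
If $\psi$ is an eigenvector of $G$ with eigenvalue $\theta\ge\theta_t$, then $t\psi=\psi-2\langle\psi,\psi_t\rangle\psi_t$. In particular, $t\psi=\psi$ if $\theta>\theta_t$.
\end{lemma}
\begin{proof}
The vector $\psi-t\psi$ lies in the $\theta$-eigenspace and vanishes outside $L\cup R$. Its restriction to $L$ therefore satisfies the eigenvalue equation of $G[L]$ for $\theta$. By the Perron--Frobenius theorem, $\psi-t\psi$ is a multiple of $\psi_t$. Taking the inner product with $\psi_t$ identifies the multiple.
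\end{proof}

\begin{lemma}\label{structure}
Every connected coloured graph $G$ admits a mirror action of a finite reflection group $\Gamma$ with the following properties.
\begin{itemize}
\item[(a)] For every flip with sides $L$ and $R$, there is a reflection $s\in\Gamma$ such that $L$ is a component of a side of $s$ and $R=sL$.
\item[(b)] The sides of each reflection $s\in\Gamma$ are non-empty. The product of the irreducible factors not containing $s$ permutes the components of each side transitively.
\end{itemize}
\end{lemma}
\begin{proof}
We use induction on $|V(G)|$. If $G$ has no flips, the trivial group will do. Otherwise, call a flip $t$ {\it principal} if $\theta_t$ is as large as possible. Let $\mathcal E$ be the span of the vectors $\psi_t$ with $t$ principal. Automorphisms permute these vectors up to sign. By Lemma \ref{perron}, a principal flip $t$ acts on $\mathcal E$ as the reflection in $\psi_t^\perp$, and every other flip acts trivially. These reflections generate a finite group $\Gamma_0$, and every reflection of $\Gamma_0$ is among them.

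Let $\pi_0(v)$ be the orthogonal projection of $1_v$ onto $\mathcal E$. This map commutes with automorphisms, and $\langle\pi_0(v),\psi_t\rangle=\psi_t(v)$ for principal $t$. So the sides of a principal flip are the sets lying over the open half-spaces of its mirror. It follows that every edge lies over a closed chamber.

Different principal flips may have the same mirror, so we still have to define an action of $\Gamma_0$ on $G$. Choose one principal flip for each mirror. Use it to lift the fold along that mirror to a map $V(G)\to V(G)$, which applies the flip on the side away from $C$ and fixes all other vertices. Over any closed chamber, this map agrees with the flip or with the identity. Let $\rho$ be the lift of a composition of folds taking every closed chamber onto $C$. Let $G'$ be the subgraph induced by the vertices over $C$.

Over each closed chamber $gC$, the map $\rho$ agrees with an automorphism of $G$ which acts on $\mathcal E$ as an element of $\Gamma_0$ taking $gC$ to $C$. Thus $\rho$ maps the subgraph over $gC$ isomorphically onto $G'$, and it is the identity on $G'$. In particular, $\rho$ is a homomorphism onto $G'$, so $G'$ is connected. Also, $G'$ has fewer vertices than $G$.

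Moreover, $\rho$ maps the fibre of $\pi_0$ over any point bijectively onto the fibre over the point of $C$ in the same orbit. For $g\in\Gamma_0$, we may therefore define $gv$ by
$$\pi_0(gv)=g\pi_0(v),\qquad\rho(gv)=\rho(v).$$
Since every edge lies over a closed chamber, this is an action by automorphisms. Together with $\pi_0$ it is a mirror action. Its reflections have connected sides, and it satisfies (a) for all principal flips.

Colour each vertex $v$ of $G'$ by the pair $(c(v),\pi_0(v))$. By induction, $G'$ has a mirror action $(\Gamma',\pi')$ satisfying (a) and (b). Extend $h\in\Gamma'$ to $G$ by requiring that $\pi_0(hv)=\pi_0(v)$ and $\rho(hv)=h\rho(v)$. This gives automorphisms of $G$ that commute with $\Gamma_0$. Then $\Gamma=\Gamma_0\times\Gamma'$, with $\pi=(\pi_0,\pi'\circ\rho)$, is a mirror action. A side in $G$ of a reflection of $\Gamma'$ is the union of the $\Gamma_0$-translates of its side in $G'$, so (b) holds.

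It remains to prove (a) for a flip $t$ which is not principal. Such a flip preserves $\pi_0$. We first claim that if a reflection $s\in\Gamma_0$ fixes a vertex $x\in L$, then $sL=L$. Indeed, $s$ also fixes $tx$. So the unit eigenvector $\psi=s\psi_t$ agrees with $\psi_t$ at $x$ and at $tx$. Evaluating Lemma \ref{perron} at $x$ gives
$$-\psi_t(x)=\psi_t(x)-2\langle\psi,\psi_t\rangle\psi_t(x).$$
Hence $\langle\psi,\psi_t\rangle=1$ and $\psi=\psi_t$, which proves the claim. The same holds for $R$.

After conjugating $t$ by an element of $\Gamma_0$, we may assume that $L$ meets $G'$. Let $L'$ be a component of $L\cap V(G')$, and let $R'=tL'$. These are the sides of a flip of $G'$. Let $s'\in\Gamma'$ be the reflection given for it by (a). Let $\Delta\le\Gamma_0$ be generated by the reflections that fix some vertex of $L'$. By the claim, $\Delta L=L$.

Let $v$ be a neighbour of $x\in L'$. The edge $xv$ lies over some closed chamber $gC$. As $\pi_0(x)\in C\cap gC$, the element $g$ fixes $\pi_0(x)$, and so $g\in\Delta$. Now $g^{-1}v$ is a neighbour of $x$ in $G'$. Either it lies in $L'$, or it lies outside $L$ and is fixed by $s'$. It follows that every neighbour of $\Delta L'$ either lies in $\Delta L'$, or lies outside $L$ and is fixed by $s'$. As $L$ is connected, $L=\Delta L'$, and $L$ is a component of a side of $s'$. Since $\pi_0(R')=\pi_0(L')$, the same argument gives $R=\Delta R'$ with the same group $\Delta$. Thus $R=s'L$.
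\end{proof}

\noindent{\bf Proof of Theorem \ref{main1}:}
Suppose first that a mirror action is transitive on $U$. By continuity and scaling, we may assume that $Z(f_u)=1$ for every $u$. For $\chi:U\to U$, write $Z[\chi]=Z((f_{\chi(u)}))$. Given a reflection, let $\varphi^+$ and $\varphi^-$ be the maps of $V(G)$ that reflect one of its two sides and fix everything else. Once the images of the fixed vertices are chosen, the sum defining $Z[\chi]$ factors into a non-negative weight and one sum for each side. The Cauchy--Schwarz inequality gives
$$Z[\chi]^2\le Z[\chi\circ\varphi^+]\,Z[\chi\circ\varphi^-].$$
So if $\chi$ maximizes $Z[\chi]$, then so do $\chi\circ\varphi^\pm$. A suitable composition of these maps sends all of $U$ to its unique vertex over $C$. Hence some constant $\chi$ is a maximizer, the maximum is $1$, and (\ref{chess}) follows.

Now suppose that $G$ satisfies the chessboard estimate on $U$. We may assume that $G$ is connected. Otherwise, add a vertex of a new colour joined to all the others. The estimate persists, as one sees by fixing the image of the new vertex and then applying H\"older's inequality to the sum over that image. A mirror action on the larger graph restricts to one on $G$.

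Let $\Gamma$ be given by Lemma \ref{structure}. Take any partition of $U$ into two non-empty parts, a flip $t$ from Lemma \ref{clean}, and the corresponding reflection $s$ from Lemma \ref{structure}(a). Both $s$ and $t$ fix every neighbour of $L$ outside $L$. So the map $\gamma$ which equals $st$ on $L$ and the identity elsewhere is an automorphism. By Lemma \ref{clean}, $\gamma a_1=sb_1$ lies in the same part as $a_1$, whereas $b_1$ does not. Therefore
\begin{equation}\label{cross}
\mbox{$s$ does not preserve the two parts of the partition.}
\end{equation}
Thus $U$ has no partition into two non-empty $\Gamma$-invariant sets, and $\Gamma$ is transitive on $U$.
{\hfill$\Box$\medskip}

For completeness, we recall Hatami's tensor power argument for (\ref{holder}). Suppose that the triangle inequality holds and that $\|h_e\|_H\le1$ for all $e$. Put $h=\sum_eh_e^{\otimes2k}$. Every term in the expansion of $t_H(h)$ is non-negative, so $t_H((h_e))^{2k}\le t_H(h)\le m^m$. Letting $k\to\infty$ and rescaling gives (\ref{holder}). Conversely, (\ref{holder}) gives the triangle inequality on expanding $t_H(h+h')$, and it gives $\int|h|\le\|\,|h|\,\|_H$. This applies to both real and non-negative functions. In particular, norming $r$-graphs are weakly norming.

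\medskip
\noindent{\bf Proof of Theorem \ref{main2}:}
Let $\widehat H$ be the vertex-edge incidence graph of $H$, with colour classes $V_1,\ldots,V_r$ and $U=E(H)$. Then (\ref{holder}) for non-negative functions is equivalent to the chessboard estimate for $\widehat H$ on $U$, as we now check.

Given data for (\ref{chess}), we may assume that each $w_i$ is a probability distribution. Then $Z((f_e))=t_H((h_e))$ for the step functions given by
\begin{equation}\label{encode}
h_e(x_1,\ldots,x_r)=\sum_yf_e(y)\prod_{i=1}^rW(x_i,y).
\end{equation}
Conversely, any functions $h_e$ on $[N]^r$ arise in this way. Take $\Omega=[N]^r\cup([r]\times[N])$, join $y\in[N]^r$ to each $(i,y_i)$ with weight $1$, let $w_i$ be uniform on $\{i\}\times[N]$, and let $f_e=h_e$ on $[N]^r$. General bounded functions are handled by approximation with step functions.

Suppose that $\widehat H$ has a mirror action which is transitive on $E(H)$. Fix an edge $e$ and take $C$ to contain $\pi(e)$. A reflection fixing $e$ fixes each $e_i$, since $e_i$ is the only neighbour of $e$ in its colour. For any other reflection, $\pi(e_i)$ lies on the mirror or on the same side as $\pi(e)$. Hence every $\pi(e_i)$ lies in $C$, and the stabilizer of $e_i$ is generated by a set $S_i$ of simple reflections. The edges of $H$ are the translates of $e$, so $H$ is the corresponding reflection $r$-graph.

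Conversely, given a reflection $r$-graph, choose $\lambda_i\in C$ with stabilizer $\langle S_i\rangle$. Put $\pi(g\langle S_i\rangle)=g\lambda_i$ and $\pi(e)=\sum_i\pi(e_i)$. The vertices of an edge lie over a common closed chamber, so this defines a mirror action on $\widehat H$ which is transitive on $E(H)$. Theorem \ref{main1} completes the proof.
{\hfill$\Box$\medskip}

\noindent{\bf Proof of Corollary \ref{cor}:}
Suppose the inequality holds. Scaling a single $h_a$ shows that all vertices of $A$ have degree $d=m/|A|$. The choice $h_a(x,y)=f_a(x)^{1/d}W(x,y)$ then gives the chessboard estimate on $A$. Conversely, for functions $h_a$ on $[N]^2$, take $\Omega=(A\times[N])\cup[N]$ and $W((a,x),y)=h_a(x,y)$. Let $f_a$ be uniform on $\{a\}\times[N]$, and let the weight for $B$ be uniform on $[N]$. Then (\ref{chess}) is the required inequality, which extends to all bounded functions by approximation. So the equivalence follows from Theorem \ref{main1}. Taking one $h_a$ equal to $h$ and the others equal to $1$ gives $t_H(h)^{1/|A|}\ge\int(\int h\,dy)^d\,dx\ge(\int h)^d$.
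{\hfill$\Box$\medskip}

\section{Proof of Theorem \ref{main3}}

Throughout this section, $\Gamma=\Gamma_1\times\cdots\times\Gamma_k$ has a mirror action on $\widehat H$ which is transitive on $E(H)$. The $\Gamma_j$ are irreducible and act non-trivially. Let $C_j$ be the set of indices $i$ such that $\Gamma_j$ acts non-trivially on $V_i$. A vertex of $H$ is {\it interior} for a reflection $s$ if $s$ fixes every edge containing it. For an edge $e$ fixed by $s$, put
$$J(s,e)=\{i:e_i\mbox{ is interior for }s\}.$$
The condition in Theorem \ref{main3} asks that, for $s\in\Gamma_j$, we have $C_{j'}\subseteq J(s,e)$ for some $j'<j$.

The reason for this condition is that the Cauchy--Schwarz inequality across a mirror needs the fixed edges to contribute a non-negative weight. An earlier factor acting on interior vertices supplies such a weight. For the converse, the exploration of the previous section shows that the fixed edges do contribute non-negatively, and we recover the earlier factor from this.

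\begin{lemma}\label{interior}
Let $s\in\Gamma_j$ fix $e$. Then $J(s,e)\subseteq C_j$. If $e'$ meets $e$ in an interior vertex, then $J(s,e')=J(s,e)$.
\end{lemma}
\begin{proof}
Let $D$ be the irreducible component containing the root of $s$ in the root system of the stabilizer of $e$. Let $D_i\supseteq D$ be the corresponding component for the stabilizer of $e_i$. The edges containing $e_i$ are the images of $e$ under this stabilizer, and the images of the root of $s$ have the same span as $D_i$. So $e_i$ is interior exactly when $D_i$ is orthogonal to $\pi(e)$, that is, when $D_i=D$.

If $i\notin C_j$, then $D_i$ is the whole root system of $\Gamma_j$. This differs from $D$, since $\Gamma_j$ acts non-trivially. If $e'$ meets $e$ in an interior vertex $e_i$, then $e'=ge$ for some $g$ fixing $e_i$. This $g$ preserves $D_i=D$, and the second statement follows.
\end{proof}

\begin{lemma}\label{suff}
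If the condition in Theorem \ref{main3} holds, then $H$ is norming.
\end{lemma}
\begin{proof}
Call a family $(h_e)$ of real functions {\it $j$-symmetric} if $h_{ge}=h_e$ for all $g\in\Gamma_1\times\cdots\times\Gamma_j$. We prove two statements by induction on $j$.
\begin{itemize}
\item[(A$_j$)] If $(h_e)$ is $(j-1)$-symmetric and $s\in\Gamma_j$ is a reflection, then the product of the $h_e$ over the edges fixed by $s$, integrated over the interior vertices, is non-negative.
\item[(B$_j$)] If $(h_e)$ is $j$-symmetric, then $\prod_eh_e$, integrated over the vertices in the parts indexed by $C_j$, is non-negative.
\end{itemize}
For (A$_j$), group the fixed edges by the value $J$ of $J(s,e)$. By Lemma \ref{interior}, different groups share no interior vertex. Each group is invariant under the earlier factors, as these commute with $s$. Choose $j'<j$ with $C_{j'}\subseteq J$, and apply (B$_{j'}$) to the family that equals $h_e$ on the group and $1$ elsewhere. This shows that each group contributes a non-negative factor.

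For (B$_j$), take any reflection $s\in\Gamma_j$. The interior vertices and the vertices moved by $s$ all lie in parts indexed by $C_j$. Integrating over the former gives a non-negative weight by (A$_j$), and integrating over the latter gives a square.

Now fix real functions $h_e$, and choose $\chi:E(H)\to E(H)$ to maximize $|t_H((h_{\chi(e)}))|$. Suppose that $\chi$ is invariant under $\Gamma_1,\ldots,\Gamma_{j-1}$. By (A$_j$), the Cauchy--Schwarz argument from the proof of Theorem \ref{main1} applies to every reflection of $\Gamma_j$. The folds preserve the invariance already obtained. Composing them gives a maximizer that is also invariant under $\Gamma_j$. Eventually we reach a constant maximizer. Hence $|t_H((h_e))|\le\max_e|t_H(h_e)|$, and rescaling gives (\ref{holder}).
\end{proof}

We turn to necessity. A single edge satisfies the theorem with the trivial group. So let $H$ be a connected norming $r$-graph with $m\ge2$. Let $\Gamma$ be given by Lemma \ref{structure} for $\widehat H$. By the proofs of Theorems \ref{main1} and \ref{main2}, it is transitive on $E(H)$.

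For $J\subseteq[r]$, consider the equivalence relation on edges generated by meeting in a part indexed by $J$. A {\it $J$-residue} is an equivalence class, together with the vertices of its edges in those parts. The remaining vertices of its edges are its {\it attachments}. We regard a residue as a subgraph of $\widehat H$. Homomorphisms between residues must preserve colours and fix attachments. A residue is {\it rigid} if its only endomorphism is the identity. By edge-transitivity, all $J$-residues have the same size.

\begin{lemma}\label{even}
For every partition of $E(H)$ into two non-empty parts, there is a flip as in Lemma \ref{clean} with the following property. Delete $L$, $R$ and their neighbours from $\widehat H$. Then every component which is a rigid residue is isomorphic to an even number of components, counting itself.
\end{lemma}
\begin{proof}
First, $t_H\ge0$. If $t_H(h)<0$, choose a constant $a>0$ so that the block-diagonal function $h\oplus a$ has $t_H(h\oplus a)=0$. Putting $h\oplus0$ on one edge and $h\oplus a$ on the others then contradicts (\ref{holder}).

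By (\ref{encode}), inequality (\ref{chess}) therefore holds for $\widehat H$ with real $f_u$. Call a host {\it signed} if $w_U$ is allowed to take negative values. The proof of Lemma \ref{variation} applies to signed hosts with $Z_0>0$, and these are dense. The proof of Lemma \ref{step} applies to signed hosts without change. So the final set of states in Lemma \ref{clean} satisfies $\sum_\sigma K_\sigma\ge0$ for every signed host.

Place the central vertices at distinct ghosts $p_1,\ldots,p_\ell$. Then $K_\sigma=\prod_Dy_D$, where $D$ runs over the components of the unlabelled part of $\widehat H$ and $y_D$ is the weighted count of maps of $D$ into the host. We compare components from different states by treating them as coloured graphs with edges to the labels $1,\ldots,\ell$. Add to the host a disjoint copy of a component $D$, joined to the ghosts in the same way. Give it $\mu=1$, with the indicator functions of its colours as colour weights and of its edges as $W$. This increases each $y_{D'}$ by the number of homomorphisms from $D'$ to $D$. If $D$ is a rigid residue, we may instead negate $w_U$ at one edge of the copy, and this decreases $y_D$ by $1$.

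Suppose that $D$ is a rigid $J$-residue and that there are homomorphisms in both directions between $D$ and a component $D'$. Then $D'$ is isomorphic to $D$. Indeed, the homomorphism to $D$ shows that every edge in $D'$ has its unlabelled vertices exactly in the parts indexed by $J$. No edge of $H$ is central, since a fixed edge has all its vertices fixed. So $D'$ is a $J$-residue, and has the same size as $D$. The composite $D\to D'\to D$ is the identity, so both maps are isomorphisms.

Group the components that occur into classes, two being in the same class if each maps to the other. Choose a class to which no other class maps, and let $N$ be the largest number of components from this class in one state. Add $\lambda$ copies of a member of the class, and let $\lambda\to\infty$. The coefficient of $\lambda^N$ in $\sum_\sigma K_\sigma$ must be non-negative for every signed host. It is a sum, with positive coefficients, over the states attaining $N$, of the products of their remaining $y_D$.

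If the class contains a rigid residue, then using negated copies multiplies this coefficient by $(-1)^N$. The coefficient is positive when all the $y_D$ equal $1$, so $N$ is even. Now repeat the argument with the new sum, in which the chosen class no longer appears. Any state that survives to the end has the required property.
\end{proof}

\begin{lemma}\label{rigid}
If a residue $K$ is not rigid, then $\widehat H$ has a flip with both sides contained in $K$.
\end{lemma}
\begin{proof}
Let $K$ be a $J$-residue containing $e$, and let $\widehat K$ be the subgraph of $\widehat H$ formed by $K$ and its attachments. The stabilizers of $e$ and of the $e_i$ with $i\in J$ generate a reflection group $\Gamma_K$. It acts on $\widehat K$, transitively on the edges of $H$ in $K$. Let $\phi$ be a non-identity endomorphism, and let $A$ be the adjacency matrix of $\widehat K$. Put $\beta_n(v)=(A^n(v,z))_z$, where $z$ ranges over the attachments.

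We claim that $\beta_n(\phi v)=\beta_n(v)$ for all $n$ and $v$. This is clear for $n=0$. The map $\beta_n$ is $\Gamma_K$-equivariant, and the neighbours of $v$ of a given colour form one orbit of the stabilizer of $v$. So $\beta_n$ takes each of its values on them equally often. By induction, this set of values is contained in the corresponding set for $\phi v$. The two sets have the same size, as $v$ and $\phi v$ lie in one orbit. They are therefore equal, and summing over neighbours gives the claim for $n+1$.

Choose $v$ with $\phi v\ne v$. These two vertices lie in one $\Gamma_K$-orbit, so some mirror of $\Gamma_K$ strictly separates them. Let $t$ be the flip of $\widehat K$ which interchanges the component of $v$ in its side with the mirror image of that component. Then $\psi_t(v)>0\ge\psi_t(\phi v)$.

Suppose that $t$ moves an attachment. Let $\xi$ equal $\psi_t$ on the attachments and $0$ elsewhere. Then $t\xi=-\xi$ and $\langle\xi,\psi_t\rangle>0$. By Lemma \ref{perron}, the projection of $\xi$ onto the $\theta_t$-eigenspace of $A$ is a non-zero multiple of $\psi_t$. This projection is a polynomial in $A$ applied to $\xi$. By the claim it takes the same value at $v$ and $\phi v$, a contradiction. So $t$ fixes the attachments, and extends by the identity to a flip of $\widehat H$.
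\end{proof}

Let $X_j$ be the orbit of a fixed edge under $\Gamma_j$. Stabilizers are generated by reflections, so they split as products over the factors. We may thus identify $E(H)$ with $X_1\times\cdots\times X_k$. Two edges meet in $V_i$ exactly when their coordinates do so in every $X_j$. Call $\Gamma_j$ {\it split} if $X_j$ is not connected through the parts indexed by $C_j$.

\begin{lemma}\label{factor}
Write edges as $(x,y)$, where $x\in X_j$ and $y$ collects the other coordinates.
\begin{itemize}
\item[(a)] Let $L$ be a component of a side of a reflection $s\in\Gamma_j$. The edges in $L$ form a set $X^+\times Y$. Here $X^+$ consists of all elements of $X_j$ on that side, and $Y$ is an equivalence class for meeting in the parts indexed by $C_j$. The parts that meet $L$ are exactly those indexed by $C_j$.
\item[(b)] If $\Gamma_j$ is split, then the edges of $X_j$ are pairwise disjoint in the parts indexed by $C_j$.
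\end{itemize}
\end{lemma}
\begin{proof}
The side on which a vertex or edge lies depends only on its $j$th coordinate. So if $(x,y)$ and $(x',y')$ meet in a vertex of $L$, then $(x,y'')\in L$ implies $(x',y'')\in L$. Hence the edges in $L$ form a product, whose first factor is $X^+$ by Lemma \ref{structure}(b). For $i\in C_j$, irreducibility implies that $s$ moves some vertex of $V_i$. So some $x\in X^+$ has its $i$th vertex on that side. Thus $L$ meets $V_i$, and $Y$ is closed under meeting in $V_i$. As $L$ is connected, (a) follows. We also see that $X^+$ is connected through the parts indexed by $C_j$.

For (b), call the components of $X_j$ through these parts {\it blocks}. By the last remark, a reflection either moves edges in only one block, or has two blocks as its sides. Distinct reflections $s,s'$ have distinct pairs of sides in $X_j$. Otherwise the rotation $ss'$ would fix the sum of the points $\pi(x)$ on one side, although this sum is not orthogonal to the root of $s$.

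Suppose that $s$ moves edges in only one block. As there are several blocks, some reflection $s'$ has this block as a side. Then $s$ and $s'$ do not commute, but $ss's$ has the same sides as $s'$, a contradiction. So no reflection is of the first kind. If two edges met in a part indexed by $C_j$, some reflection fixing their common vertex would be of the first kind. This proves (b).
\end{proof}

\noindent{\bf Proof of Theorem \ref{main3}:}
Sufficiency is Lemma \ref{suff}. For necessity, order the factors by increasing $|C_j|$, putting non-split factors before split ones in case of a tie. Call a reflection $s\in\Gamma_j$ {\it admissible} if, for every edge $e$ that it fixes, $C_{j'}\subseteq J(s,e)$ for some $j'<j$. This property is invariant under conjugation. So all reflections of the subgroup $\Gamma_j^*$ generated by the admissible ones are admissible.

We claim that either $\Gamma_j^*$ is transitive on $X_j$, or $\Gamma_j$ is split and $|X_j|$ is even. Suppose that $\Gamma_j^*$ is not transitive. Partition $E(H)$ according to whether the $j$th coordinate lies in a given $\Gamma_j^*$-orbit. Take a flip from Lemma \ref{even}, with sides $L$ and $R$, and let $s$ be the corresponding reflection. By (\ref{cross}), $s$ lies in $\Gamma_j$ and is not admissible. Let $e=(x,y)$ be an edge that witnesses this, and put $J=J(s,e)$. Since $J$ does not depend on $y$, we may take $y\in Y$, in the notation of Lemma \ref{factor}.

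Let $K$ be the $J$-residue of $e$. By Lemma \ref{interior}, its edges are fixed by $s$ and have their second coordinate in $Y$, and its vertices are interior while its attachments are not. An attachment belonging to an edge $(x',y')$ of $K$ therefore lies in some edge $(x'',y'')$ with $x''\in X^+$. It then also lies in $(x'',y')\in L$. So $K$ is one of the components considered in Lemma \ref{even}. There are two cases.

If $K$ is not rigid, Lemma \ref{rigid} gives a flip with both sides in $K$. By Lemmas \ref{structure}(a) and \ref{factor}(a), the corresponding reflection lies in a factor $\Gamma_{j'}$ with $C_{j'}\subseteq J\subseteq C_j$. By the choice of $e$ we have $j'\ge j$, so these three sets are equal. Then $\Gamma_j$ is split, because $s$ fixes a whole $C_j$-residue but not all of $X_j$. On the other hand, $\Gamma_{j'}$ is not split, by Lemma \ref{factor}(b), because one of its reflections moves an edge within a $C_{j'}$-residue. This gives $j'<j$, a contradiction.

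So $K$ is rigid, and by Lemma \ref{even} there is another component $K'$ isomorphic to it. Interchanging $K$ and $K'$ is a flip, and as before it follows that $J=C_j$ and that $\Gamma_j$ is split. By Lemma \ref{factor}, the residue $K$ has $|X_j|$ translates under $\Gamma_j$. All have the same attachments, and two of them are $L$ and $R$.

Any component $K'\ne K$ isomorphic to $K$ is one of these translates. To see this, consider the reflections corresponding to the flips that interchange $K'$ with $K$ and with $L$. If neither lay in $\Gamma_j$, both would commute with $s$, and $K'$ would be both fixed and moved by $s$. Hence exactly $|X_j|-2$ components are isomorphic to $K$. So $|X_j|$ is even, and the claim is proved.

If $\Gamma_j^*$ is transitive on $X_j$, replace $\Gamma_j$ by $\Gamma_j^*$. Otherwise, replace it by a reflection group of order $|X_j|$, which is dihedral or of order two. Let this group act simply transitively on $X_j$, fixing the parts outside $C_j$. By Lemma \ref{factor}(b), this presents $X_j$ as a reflection $r$-graph in which no reflection fixes an edge.

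Now $H$ is a reflection $r$-graph for the product of the new groups. Each of them has at least one irreducible factor, and its factors act non-trivially and move only parts indexed by the corresponding $C_j$. Listing these factors in the order of $j$ gives the condition in the theorem.
{\hfill$\Box$\medskip}

\section{Concluding Remarks}

$\bullet$ The group in Lemma \ref{structure} can be computed from the graph, and the chessboard estimate holds on $U$ exactly when this group is transitive on $U$. So the estimate is decidable, as are the norming and weakly norming properties of hypergraphs. This contrasts with the undecidability of general linear inequalities between homomorphism densities \cite{HN}.

$\bullet$ Reflections that fix edges cannot be avoided in Theorem \ref{main3}. Replace each edge of $K_n$ by two paths of length two. The resulting graph is norming, with $\Gamma_1$ interchanging the two paths in every pair and $\Gamma_2$ the symmetric group. In any mirror action on this graph, a reflection induces a transposition or the identity on the $n$ branch vertices. So an edge-transitive group has order at least $n!$. For $n\ge5$ this exceeds the number $2n(n-1)$ of edges, and some reflection must fix an edge. The description of norming graphs conjectured by Conlon (see \cite[Conjecture 1.4]{LSi}) is therefore slightly too narrow.

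$\bullet$ Our results do not determine which graphs satisfy Sidorenko's inequality itself. The proof starts from the fact that (\ref{chess}) is an equality for every $W$ once the $f_u$ coincide, so that we may differentiate at an arbitrary host. For Sidorenko's inequality there is no comparable supply of equality cases. The same obstacle arises for the domination property considered in \cite{CFS}, which asks that $\|h\|_H\ge\|h\|_{H'}$ for all subgraphs $H'$.

$\bullet$ The exploration in Lemma \ref{step} uses weights of very different sizes. It would be interesting to know which graphs satisfy (\ref{holder}) for all functions with values in a fixed interval $[1-\epsilon,1+\epsilon]$.

\end{document}
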